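\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{maincor}[theorem]{Corollary}
\newtheorem*{question}{Question}
\newtheorem*{questions}{Questions}
\numberwithin{equation}{section}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\def \Z {{\mathbb Z}}
\def \Q {{\mathbb Q}}
\def \H {{\mathbb H}}
\def \HP {{\mathbb{HP}}}
\def \cP {{\mathcal P}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{Blaschke manifolds of quaternionic type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed Riemannian manifold whose injectivity radius equals
its diameter, and which has the integral cohomology ring of $\HP^n$ for
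some $n \geq 2$.

We prove that $M$ has the Pontryagin classes of $\HP^n$. We deduce that
every homotopy equivalence from $M$ to $\HP^n$ is homotopic to a PL
homeomorphism and, if $n \geq 3$, that the cut locus of every point is PL
homeomorphic to $\HP^{n-1}$.

Together with Sato's theorem on the homotopy type of $M$, this shows that
$M$ is homeomorphic to $\HP^n$. This was the remaining case of the
topological Blaschke conjecture.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold. A basic problem is to
decide how much of the topology of $M$ can be read off from the behavior
of its geodesics.

We say that $M$ is a {\bf Blaschke manifold} if its injectivity radius is
equal to its diameter. The compact rank one symmetric spaces have this
property, and the Blaschke conjecture asserts that there are no other
examples. By theorems of Bott and Samelson, every Blaschke manifold has the
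cohomology ring of one of these spaces, called its {\bf model}; see
\cite{Be}. Berger, Kazdan, Weinstein, and Yang proved the conjecture when
the model is a sphere or a real projective space; see \cite{Be, Mc2}. For
the other models, one is led to ask the following.

\begin{questions}
Let $M$ be a Blaschke manifold.
\begin{itemize}
\item[(a)] Does $M$ have the Pontryagin classes of its model?
\item[(b)] Are the cut loci in $M$ homeomorphic to those in its model?
\item[(c)] Is $M$ homeomorphic to its model?
\end{itemize}
\end{questions}

The assertion that (c) has a positive answer is known as the {\em
topological Blaschke conjecture}. Gluck, Warner, and Yang proved it in
dimensions at most nine, by studying fibrations of spheres by great
spheres \cite{GWY}. For complex projective spaces it follows from work of
Yang and McKay \cite{Y, Mc1}. For the quaternionic and Cayley planes,
Kramer and Stolz determined the diffeomorphism type \cite{KS}. This leaves
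the models $\HP^n$ with $n \geq 3$. Here Sato proved that $M$ is homotopy
equivalent to $\HP^n$ \cite{Sa}; see also the survey \cite{Mc2}. However,
for each such $n$, surgery theory produces infinitely many manifolds which
are homotopy equivalent to $\HP^n$ and have different Pontryagin classes.
As far as we know, questions (a) and (c) were open for every $n \geq 3$.

In this paper, we study these remaining models. A Blaschke manifold $M$ has
{\bf quaternionic type} if
$$H^*(M;\Z) = \Z[v]/v^{n+1}, \quad \mbox{where } \deg v = 4
\mbox{ and } n \geq 2.$$
Our first main theorem concerns the homeomorphism type of $M$ and of its
cut loci.

\begin{theorem}\label{A}
Let $M$ be a $4n$-dimensional Blaschke manifold of quaternionic type.
\begin{itemize}
\item[(A)] If $n \geq 3$, the cut locus of every point of $M$ is PL
homeomorphic to $\HP^{n-1}$.
\item[(B)] Every homotopy equivalence $M \to \HP^n$ is homotopic to a PL
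homeomorphism.
\end{itemize}
\end{theorem}

Our second main theorem computes the characteristic classes of $M$ and of
its {\bf antipodal manifold}
$$B = \{(x,y) \in M \times M \mid d(x,y) = \operatorname{diam}(M)\},$$
which is a submanifold of codimension four. Given a generator $v$ of
$H^4(M;\Z)$, we write $u$ and $v$ for its pullbacks from the first and the
second factor of $M \times M$, respectively.

\begin{theorem}\label{B}
Let $M$ be a $4n$-dimensional Blaschke manifold of quaternionic type, and
let $\nu$ be the normal bundle of its antipodal manifold. There exist a
generator $v$ of $H^4(M;\Z)$ and an orientation of $\nu$ such that
\begin{gather*}
p(M) = \frac{(1+v)^{2n+2}}{1+4v}, \\
e(\nu) = u - v, \quad \mbox{and} \quad p_1(\nu) = 2(u+v).
\end{gather*}
\end{theorem}

Neither proof uses Sato's theorem. If we combine that theorem with
Theorem~\ref{A}(B), and with the results for the other models quoted above,
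we obtain the topological Blaschke conjecture.

\begin{maincor}\label{C}
Every Blaschke manifold of quaternionic type is PL homeomorphic to its
model. Hence, every Blaschke manifold is homeomorphic to a compact rank one
symmetric space.
\end{maincor}

\begin{example}\label{model}
Let $\gamma$ be the tautological quaternionic line bundle over $\HP^n$, and
let $v_0 = -c_2(\gamma)$. Then
$$p(\HP^n) = \frac{(1+v_0)^{2n+2}}{1+4v_0};$$
see \cite{BH}. The antipodal manifold is the space of pairs
$(\gamma_1,\gamma_2)$ of orthogonal quaternionic lines in $\H^{n+1}$, and its
normal bundle is $\operatorname{Hom}_\H(\gamma_1,\gamma_2)$. Thus,
Theorem~\ref{B} says that the characteristic classes of $M$ and $\nu$ are
those of the model.
\end{example}

\begin{remark}
We do not determine the diffeomorphism type of $M$, and we prove nothing
about its metric.
\end{remark}

Our method is adapted from the work of Li and Tolman on Hamiltonian circle
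actions with two fixed components \cite{LT}. Their key observation is that
the reduced space is a bundle over each of the two components. By comparing
the two resulting descriptions of its cohomology ring and characteristic
classes, they express the Chern classes in terms of a single unknown
integer, which they then find by computing an Euler characteristic.

In our setting, the distance function on $M \times M$ takes the place of the
moment map. Its extreme sets are the diagonal and $B$, and $B$ is a bundle
over each factor. Comparing these two bundle structures expresses the
classes of $\nu$ in terms of a single integer $a$. This does not yet
determine $p(M)$. For that, we use the fact that the cut loci of two
distinct points are always transverse, which imposes $n$ linear equations on
the $n$ Pontryagin classes of $M$. Finally, we find $a$ by computing a
signature.

Because the proof only sees rational Pontryagin classes, it cannot
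distinguish between smooth structures. This suggests a further problem.

\begin{question}
Can an exotic smooth structure on $\HP^n$ carry a Blaschke metric?
\end{question}

The paper is organized as follows. In \S\ref{background}, we review cut loci
and recall a fact from surgery theory. In \S\ref{sec:using}, we deduce
Theorem~\ref{A} from Theorem~\ref{B}. We study the antipodal manifold in
\S\ref{sec:two} and pairs of cut loci in \S\ref{sec:pairs}. In
\S\ref{sec:low}, we apply the signature theorem and prove Theorem~\ref{B}
for $n \leq 3$; we treat $n \geq 4$ in \S\ref{sec:high}. A power series
calculation is left to the appendix.

\section{Background}\label{background}

In this section, we fix notation and collect the known results that we need.
Throughout the paper, we scale the metric so that $M$ has diameter $1$. Let
$\Sigma \to M$ be the unit tangent bundle. The cut locus of a point $x$ is
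$$B_x = \{y \in M \mid d(x,y) = 1\}.$$
The following description of $B_x$ is due to Allamigeon and Warner; see
\cite[Chapter 5]{Be}.

\begin{proposition}\label{AW}
Let $M$ be a Blaschke manifold of dimension at least two, and fix $x \in M$.
\begin{enumerate}
\item The map $\exp_x$ is a diffeomorphism from the open unit ball onto
$M \smallsetminus B_x$.
\item The set $B_x$ is a closed connected submanifold, and
$\exp_x \colon \Sigma_x \to B_x$ is a smooth fiber bundle.
\item Given $y \in B_x$, a unit vector $\xi \in T_yM$ satisfies
$\exp_y(\xi) = x$ exactly if it is perpendicular to $B_x$.
\end{enumerate}
\end{proposition}

From now on, $M$ has quaternionic type and dimension $4n$. If $B_x$ has
codimension $k$, then (1) and the Thom isomorphism identify
$H^{j-k}(B_x;\Z_2)$ with the reduced cohomology
$\widetilde H^j(M;\Z_2)$. Therefore $k = 4$. By (1) and general position,
$M$ is simply connected, and hence $3$-connected. Moreover,
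$M \smallsetminus \{x\}$ deformation retracts onto $B_x$ along the geodesics
from $x$. So $B_x$ is also $3$-connected, and
\begin{equation}\label{cut}
H^*(B_x;\Z) = \Z[v]/v^n.
\end{equation}
By the integral Thom isomorphism, $B_x$ is Poincar\'e dual to $\pm v$. By
(3), reversing geodesics identifies $\Sigma_x \to B_x$ with the unit normal
bundle of $B_x$.

\begin{lemma}\label{antipodal}
The set $B$ is a closed $3$-connected submanifold of $M \times M$ of
codimension four, and both projections $B \to M$ are smooth fiber bundles.
The fiber of its normal bundle $\nu$ at $(x,y)$ is naturally isomorphic to
the normal space to $B_x$ at $y$. Finally, if $A$ is $\Z$ or a field, then
$$H^*(B;A) = A[u,v]\Big/\Big(u^{n+1},\ v^{n+1},\
\sum_{i=0}^n u^i v^{n-i}\Big).$$
\end{lemma}

\begin{proof}
The set $B$ is the image of the map $\Sigma \to M \times M$ which takes
$\xi \in \Sigma_x$ to $(x,\exp_x \xi)$. By Proposition~\ref{AW}, this map has
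constant rank $8n-4$, and its fibers are $3$-spheres. A map of constant rank
with compact domain and connected fibers has embedded image. The first
projection $B \to M$ is a submersion because $\Sigma \to M$ is; by symmetry,
so is the second. In particular, $B$ meets $\{x\} \times M$ transversely in
$B_x$, which gives the description of $\nu$. Since $M$ and $B_x$ are
$3$-connected, so is $B$.

Comparing fibers over $M$, we see that $B$ is homotopy equivalent to the
complement of the diagonal $\Delta$. The push-forward map
$H^*(\Delta;A) \to H^{*+4n}(M \times M;A)$ is injective, and its image is the
ideal generated by $\sum u^i v^{n-i}$. The last claim now follows from the
exact sequence of the pair $(M \times M, M \times M \smallsetminus \Delta)$.
\end{proof}

Let $E$ be an oriented real vector bundle of rank four with formal roots
$s_1$ and $s_2$, so that $e(E) = s_1s_2$ and $p_1(E) = s_1^2 + s_2^2$. Then
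$p_2(E) = e(E)^2$ and $p_1(E) \pm 2e(E) = (s_1 \pm s_2)^2$. Hence, for any
odd prime $p$, the first Steenrod power satisfies
\begin{equation}\label{steenrod}
\cP^1\big(p_1(E) + 2e(E)\big) = 2\big(p_1(E) + 2e(E)\big)^{\frac12(p+1)}
\mod p.
\end{equation}
If $E$ is spin, its half-spin bundles $S^+$ and $S^-$ are quaternionic line
bundles, and
\begin{equation}\label{spin}
-4c_2(S^\pm) = p_1(E) \pm 2e(E).
\end{equation}

Finally, we need a standard consequence of simply connected surgery; see
\cite{MM, Wa}.

\begin{proposition}\label{surgery}
Let $X$ be a closed smooth manifold, and let $f \colon X \to \HP^m$ be a
homotopy equivalence, where $m \geq 2$. If $f^*p(\HP^m) = p(X)$, then $f$ is
homotopic to a PL homeomorphism.
\end{proposition}

\begin{proof}
Since $L_{4m+1}(\Z) = 0$, it is enough to show that the normal invariant of
$f$ in $[\HP^m, G/PL]$ vanishes. The space $\HP^m$ has cells only in
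dimensions divisible by four, while $\pi_{4i}(G/PL) = \Z$ for $i > 0$ and
$\pi_{4i+1}(G/PL) = 0$. So this group is torsion-free. Rationally, the normal
invariant is detected by the difference between the Pontryagin classes.
\end{proof}

\section{Using Theorem~\ref{B} to determine the homeomorphism type}
\label{sec:using}

In this section, we assume Theorem~\ref{B} and prove Theorem~\ref{A}. Let $v$
be the generator given by Theorem~\ref{B}. Since $B$ is $3$-connected, $\nu$
is spin. By \eqref{spin}, its half-spin bundles satisfy
$$-c_2(S^+) = u \quad \mbox{and} \quad -c_2(S^-) = v.$$

\begin{proof}[Proof of Theorem~\ref{A}]
Fix $x \in M$ and identify $B_x$ with $\{x\} \times B_x \subset B$. Because
$B_x$ has dimension $4n-4$, the bundle $S^-|_{B_x}$ is classified by a map
$f \colon B_x \to \HP^{n-1}$, and $f^*v_0 = v$. By \eqref{cut} and
Whitehead's theorem, $f$ is a homotopy equivalence. The normal bundle of
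$B_x$ is the restriction of $\nu$, and so its total Pontryagin class is
$(1+v)^2$. Therefore,
$$p(B_x) = \frac{(1+v)^{2n}}{1+4v} = f^*p(\HP^{n-1}).$$
Claim (A) now follows from Proposition~\ref{surgery}.

Next, let $f \colon M \to \HP^n$ be a homotopy equivalence, so that
$f^*v_0 = \pm v$. We use the prime $3$ to find the sign. Since
$p_1(\nu) + 2e(\nu) = 4u$, \eqref{steenrod} implies that $\cP^1 u = 2u^2$ in
$H^*(B;\Z_3)$. By Lemma~\ref{antipodal}, the first projection $B \to M$ is
injective on cohomology. Hence $\cP^1 v = 2v^2$ in $H^*(M;\Z_3)$, and so
$\cP^1(-v) \neq 2(-v)^2$. On the other hand, $\cP^1 v_0 = 2v_0^2$ by the
splitting principle. Thus $f^*v_0 = v$, and Theorem~\ref{B} implies that
$f^*p(\HP^n) = p(M)$. Claim (B) follows from Proposition~\ref{surgery}.
\end{proof}

Corollary~\ref{C} follows by applying (B) to the homotopy equivalence
provided by the theorem below. This is the only place where we use it.

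\begin{proposition}[Sato \cite{Sa}]
A Blaschke manifold with the integral cohomology ring of $\HP^n$ is homotopy
equivalent to $\HP^n$.
\end{proposition}

\begin{remark}
When $n = 3$, we can also obtain the homotopy equivalence directly. The
manifold $M$ is built from $B_x \simeq \HP^2$ by attaching a cell along the
projection $\phi \colon S^{11} \to B_x$ of the unit normal bundle. It is
enough to extend $S^-$ over this cell, that is, to show that $\phi^*S^-$ is
trivial. Clifford multiplication identifies $\phi^*S^-$ with $\phi^*S^+$.
Since $c_2(S^+)$ vanishes on $B_x$, the bundle $S^+|_{B_x}$ is pulled back
from $B_x/S^4 \simeq S^8$, where it is classified by an element of
$\pi_7(S^3) = \Z_2$. Since $\operatorname{Sq}^4(v^2) = 0$, the composite
$S^{11} \to B_x \to S^8$ is an even element of $\pi_{11}(S^8) = \Z_{24}$.
Hence $\phi^*S^+$ is trivial.
\end{remark}

\section{The two fibrations of the antipodal manifold}\label{sec:two}

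The rest of the paper is devoted to Theorem~\ref{B}. For now, let $v$ be
either generator of $H^4(M;\Z)$. We begin by comparing the two projections of
$B$.

\begin{lemma}\label{nu}
For a suitable orientation of $\nu$, the submanifold $B$ is Poincar\'e dual
to $u - v$, and $e(\nu) = u - v$. Moreover, there exists $a \in \Z$ such that
$p_1(\nu) = a(u+v)$. Consequently, the total Pontryagin class of $\nu$ is
\begin{equation}\label{N}
N(u,v) = 1 + a(u+v) + (u-v)^2.
\end{equation}
\end{lemma}

\begin{proof}
The submanifold $B$ meets each slice $\{x\} \times M$ and $M \times \{y\}$
transversely in a cut locus. So its dual class has the form $\pm u \pm v$.
This class vanishes on the diagonal, which is disjoint from $B$; hence it is
$\pm(u-v)$. Its restriction to $B$ is the Euler class of $\nu$.

By Lemma~\ref{antipodal}, $u$ and $v$ form a basis for $H^4(B;\Z)$. The
diffeomorphism $(x,y) \mapsto (y,x)$ preserves $B$, and therefore it
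preserves $p_1(\nu)$. Since it exchanges $u$ and $v$, the second claim
follows. Finally, $p_2(\nu) = e(\nu)^2$.
\end{proof}

Note that replacing $v$ by $-v$ has the effect of replacing $a$ by $-a$. The
Steenrod powers give a first restriction on this integer.

\begin{lemma}\label{congruence}
If $p$ is an odd prime and $p \leq 2n-3$, then $a = \pm 2 \mod p$.
\end{lemma}

\begin{proof}
Write $p = 2h+1$, and let
$$\omega = p_1(\nu) + 2e(\nu) = (a+2)u + (a-2)v.$$
Since $u$ and $v$ are pulled back from $M$, the class $\cP^1\omega$ is a
linear combination of $u^{h+1}$ and $v^{h+1}$. By \eqref{steenrod}, it is
also equal to $2\omega^{h+1}$. Because $h+1 \leq n-1$,
Lemma~\ref{antipodal} shows that the monomials of degree $h+1$ in $u$ and $v$
are linearly independent in $H^*(B;\Z_p)$. Comparing the coefficients of
$u^h v$, we find that
$$2(h+1)(a+2)^h(a-2) = 0 \mod p.$$
Since $2(h+1) = 1 \mod p$, the claim follows.
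\end{proof}

\section{Pairs of cut loci}\label{sec:pairs}

The goal of this section is to show that the integer $a$ determines all the
Pontryagin classes of $M$.

\begin{proposition}\label{pontryagin}
Let $M$ be a $4n$-dimensional Blaschke manifold of quaternionic type, and let
$a$ be as in Lemma~\ref{nu}. Then
$$p(M) = \frac{(1 + av + v^2)^{n+1}}{1 + 2av}.$$
\end{proposition}

The geometric input is the following observation.

\begin{lemma}\label{transverse}
If $x \neq z$, then $B_x$ and $B_z$ are transverse.
\end{lemma}

\begin{proof}
Otherwise, there exist $y \in B_x \cap B_z$ and a unit vector
$\xi \in T_yM$ which is perpendicular to both. By Proposition~\ref{AW}(3),
$x = \exp_y(\xi) = z$.
\end{proof}

We will apply this to all pairs $(x,z)$ at once. Let $u$, $v$, and $w$ be the
pullbacks of our generator from the three factors of $M^3$, and orient $M$ so
that $\int_M v^n = 1$. Define
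\begin{gather*}
\overline C = \{(x,y,z) \in M^3 \mid (x,y) \in B \mbox{ and } (z,y) \in B\},
\quad \mbox{and} \\
C = \{(x,y,z) \in \overline C \mid x \neq z\}.
\end{gather*}

\begin{lemma}\label{vanish}
If a class $\varphi \in H^*(M^3;\Q)$ vanishes on $C$, then
$$\varphi \cdot (u-w)(u-v)(w-v) = 0 \quad \in H^*(M^3;\Q).$$
\end{lemma}

\begin{proof}
Since the second projection $B \to M$ is a submersion, $\overline C$ is the
transverse intersection of two preimages of $B$. By Lemma~\ref{nu}, it is a
closed submanifold which is Poincar\'e dual to $(u-v)(w-v)$. The class $u-w$
vanishes on the submanifold $\overline C \smallsetminus C$, and hence on a
tubular neighborhood of it in $\overline C$. This neighborhood and $C$ form
an open cover of $\overline C$, and so $\varphi \cdot (u-w)$ vanishes on
$\overline C$. Now push forward to $M^3$.
\end{proof}

We also need an elementary calculation. Let
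$$N_0 = N(0,v) = 1 + av + v^2,$$
and define power series $S_k \in \Q[[v]]$ by
$$\frac{u-v}{N(u,v)} = \sum_{k \geq 0} S_k u^k.$$

\begin{lemma}\label{hankel}
For all $k \geq 2$,
$$S_{k-1}^2 - S_{k-2}S_k = \frac{1+2av}{N_0^{k+1}}.$$
\end{lemma}

\begin{proof}
Let $b = a - 2v$, so that $N(u,v) = N_0 + bu + u^2$. Then
\begin{gather*}
N_0S_0 = -v, \qquad N_0S_1 + bS_0 = 1, \quad \mbox{and} \\
N_0S_k + bS_{k-1} + S_{k-2} = 0 \quad \forall\ k \geq 2.
\end{gather*}
Let $W_k = S_{k-1}^2 - S_{k-2}S_k$. For $k \geq 2$, the recurrence gives
$$N_0W_{k+1} = -S_k(bS_{k-1} + S_{k-2}) + S_{k-1}(bS_k + S_{k-1}) = W_k.$$
Moreover,
\begin{align*}
N_0W_2 &= S_1(1 - bS_0) + S_0(bS_1 + S_0) = S_1 + S_0^2 \\
&= \frac{N_0 + bv + v^2}{N_0^2} = \frac{1+2av}{N_0^2}.
\end{align*}
The claim follows by induction.
\end{proof}

We can now compute the Pontryagin classes.

\begin{proof}[Proof of Proposition~\ref{pontryagin}]
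Write $p(M) = P(v)$, where $P$ is a polynomial and $P(0) = 1$. Given
$(x,y,z) \in C$, Lemma~\ref{transverse} shows that the normal spaces to $B_x$
and to $B_z$ at $y$ span an $8$-dimensional subspace of $T_yM$. The
orthogonal complements of these subspaces form a real vector bundle $R \to C$
of rank $4n-8$. By Lemmas~\ref{antipodal} and \ref{nu}, the rational
Pontryagin class of $R$ is the restriction to $C$ of
$$\Phi = \frac{P(v)}{N(u,v)\,N(w,v)} \quad \in H^*(M^3;\Q).$$
Let $\Phi_j$ be the component of $\Phi$ which has degree $j$ in $u$, $v$, and
$w$. Since $R$ has rank $4n-8$, the class $\Phi_j$ vanishes on $C$ for all
$j > 2n-4$. Hence, by Lemma~\ref{vanish},
$$\int_{M^3} \Phi_{2n-4+k} \cdot u\, v^{n-k} (u-w)(u-v)(w-v) = 0
\quad \forall\ k \in \{1,\dots,n\}.$$
This integral is the coefficient of $u^n w^n v^k$ in
$$P(v)\,(u^2 - uw)\, \frac{u-v}{N(u,v)} \cdot \frac{w-v}{N(w,v)}.$$
The coefficient of $u^nw^n$ in this series is
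$P(v)(S_{n-2}S_n - S_{n-1}^2)$. Therefore, by Lemma~\ref{hankel}, the
coefficients of $v,\dots,v^n$ in
$$P(v)\, \frac{1+2av}{N_0^{n+1}}$$
all vanish. The constant term is $1$. Since $H^*(M;\Z)$ is torsion-free, this
proves the proposition.
\end{proof}

\section{Proof of Theorem~\ref{B} in low dimensions}\label{sec:low}

By Lemma~\ref{nu} and Proposition~\ref{pontryagin}, Theorem~\ref{B} is now
reduced to the claim that $a = \pm 2$. To prove this, we apply the signature
theorem to $M$, to a cut locus, and to the intersection of two cut loci.

\begin{lemma}\label{Y}
If $z \in B_x$, then $Y = B_x \cap B_z$ is a closed submanifold with the
Betti numbers of $\HP^{n-2}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{transverse}, $Y$ has codimension four in $B_x$, and its normal
bundle is orientable. Consider the function $d(z,\cdot)^2$ on
$B_x \smallsetminus Y$. It is a smooth proper map to $[0,1)$, and it has a
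nondegenerate minimum at $z$.

Suppose that $y$ is another critical point, and let $r = d(y,z) \in (0,1)$.
The minimal geodesic from $y$ to $z$ is perpendicular to $B_x$ at $y$. By
Proposition~\ref{AW}(3), its continuation reaches $x$ at time $1$. Hence
$d(z,x) \leq 1 - r$, which is impossible because $z \in B_x$.

Therefore, $B_x \smallsetminus Y$ is contractible. By the Thom isomorphism,
$H^{j-4}(Y;\Z) \simeq \widetilde H^j(B_x;\Z)$ for all $j$. The claim follows
from \eqref{cut}.
\end{proof}

Let $Q(t) = \sqrt t/\tanh \sqrt t$ be the power series of the $L$-genus, and
let $\lambda_1$ and $\lambda_2$ be the roots of $\lambda^2 - a\lambda + 1$.
For $m \geq 0$, define $\sigma_m(a)$ to be the coefficient of $v^m$ in
\begin{equation}\label{sigma}
\frac{Q(\lambda_1v)^{m+1}\, Q(\lambda_2v)^{m+1}}{Q(2av)}.
\end{equation}
This is a polynomial in $a$ with rational coefficients. By
Example~\ref{model} and the signature theorem, $\sigma_m(2)$ is the signature
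of $\HP^m$; it is $1$ if $m$ is even and $0$ if $m$ is odd.

\begin{proposition}\label{signature}
The integer $a$ of Lemma~\ref{nu} satisfies
$$\sigma_m(a) = \sigma_m(2) \quad \forall\ m \in \{n-2,\, n-1,\, n\}.$$
\end{proposition}

\begin{proof}
Let $X$ be $Y$, $B_x$, or $M$, according to whether $m$ is $n-2$, $n-1$, or
$n$. Then $X$ has dimension $4m$, and we may orient it so that it is
Poincar\'e dual to $v^{n-m}$. Thus $\int_X v^m = 1$. By \eqref{cut} and
Lemma~\ref{Y}, $X$ has the Betti numbers of $\HP^m$. Hence, its signature is
$\sigma_m(2)$.

On the other hand, the normal bundle of $X$ is a sum of $n-m$ bundles, each
of which is restricted from the normal bundle of a cut locus and has total
Pontryagin class $N_0$. By Proposition~\ref{pontryagin},
$$p(X) = \frac{N_0^{m+1}}{1+2av}
= \frac{(1+\lambda_1v)^{m+1}(1+\lambda_2v)^{m+1}}{1+2av}.$$
So the signature theorem shows that $X$ has signature $\sigma_m(a)$.
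\end{proof}

\begin{proof}[Proof of Theorem~\ref{B} when $n \leq 3$]
In this case, we may take $m = 2$ in Proposition~\ref{signature}. Since
$$\frac{(1+av+v^2)^3}{1+2av} = 1 + av + (3+a^2)v^2 + \cdots,$$
we obtain
$$1 = \sigma_2(a) = \frac{7(3+a^2) - a^2}{45} = \frac{21 + 6a^2}{45}.$$
Hence $a = \pm 2$. After replacing $v$ by $-v$ if necessary, we have $a = 2$.
\end{proof}

\section{Proof of Theorem~\ref{B} in high dimensions}\label{sec:high}

For large $m$, we do not attempt to find all the roots of
$\sigma_m - \sigma_m(2)$. Instead, we choose a prime modulo which $2$ is a
simple root, and then apply Lemma~\ref{congruence}. Let $\Z_{(p)}$ denote the
integers localized at $p$. The following lemma is proved in the appendix.

\begin{lemma}\label{simple}
Let $p$ be a prime such that $m+3 \leq p \leq 2m+1$. Then the polynomial
$p\,\sigma_m$ has coefficients in $\Z_{(p)}$, and $p\,\sigma_m'(2)$ is a unit
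in $\Z_{(p)}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{B} when $n \geq 4$]
By Bertrand's postulate, there exists a prime $p$ such that $n < p < 2n-2$.
By Lemma~\ref{congruence}, after replacing $v$ by $-v$ if necessary, we may
assume that
$$a = 2 \mod p.$$
Let $m = n-2$; then $m+3 \leq p \leq 2m+1$. By Lemma~\ref{simple}, we can
write
$$p\,\big(\sigma_m(t) - \sigma_m(2)\big) = (t-2)\,G(t),$$
where $G \in \Z_{(p)}[t]$ and $G(2)$ is a unit. Since $a = 2 \mod p$, the
number $G(a)$ is also a unit, and in particular it is not zero. By
Proposition~\ref{signature}, $(a-2)\,G(a) = 0$. Therefore $a = 2$, and the
theorem follows from Lemma~\ref{nu} and Proposition~\ref{pontryagin}.
\end{proof}

\appendix
\section{The signature polynomials}

In this appendix, we regard $a$ as a variable and prove Lemma~\ref{simple}.
We first compute the derivative.

\begin{lemma}\label{derivative}
Let $j = m+1$, and let $\epsilon_j$ be $1$ if $j$ is odd and $0$ if $j$ is
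even. Then
$$4\,\sigma_m'(2) = \sum_{i=1}^{j} \frac{1 + (-1)^{j-i} j}{2i-1}
\ - \ 2\epsilon_j.$$
\end{lemma}

\begin{proof}
Let $g(t) = \log\cosh(2\sqrt t) = 2t + \cdots$. Define power series in $v$ by
$$\tau = \frac{v}{Q(\lambda_1v)\,Q(\lambda_2v)}
= \tanh\sqrt{\lambda_1v}\ \tanh\sqrt{\lambda_2v}
\quad \mbox{and} \quad \Gamma = \frac1a\, g\Big(\frac{av}{2}\Big).$$
Since $g'(t) = 2/Q(4t)$, we have $d\Gamma = dv/Q(2av)$. By \eqref{sigma},
$$\sigma_m(a) = \Res_{v=0} \frac{d\Gamma}{\tau^{m+1}}.$$
Because $\tau = v + \cdots$, we may use $\tau$ as a coordinate. Thus
$\sigma_m(a)$ is $j$ times the coefficient of $\tau^j$ in $\Gamma$.

Let $\eta = \artanh\tau$. Since
$\big(\sqrt{\lambda_1} \pm \sqrt{\lambda_2}\big)^2 = a \pm 2$, the addition
formula for $\cosh$ gives
$$\eta = \frac12\, g\Big(\frac{(a+2)v}{4}\Big)
- \frac12\, g\Big(\frac{(a-2)v}{4}\Big).$$
When $a = 2$, we have $\Gamma = \eta = \frac12 g(v)$. The derivatives with
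respect to $a$ at $a = 2$, with $v$ held fixed, are
$$\partial_a\Gamma = \frac{vg'(v) - g(v)}{4} \quad \mbox{and} \quad
\partial_a\eta = \frac{vg'(v) - 2v}{8}.$$
By the chain rule, the derivative of $\Gamma$ at $a = 2$ with $\tau$ held
fixed is
$$\dot\Gamma = \partial_a\Gamma - \partial_a\eta
= \frac{vg'(v) - 2g(v) + 2v}{8}.$$

Now set $a = 2$ and $v = \alpha^2$. Then $\alpha = \artanh\sqrt\tau$, and
$$g(v) = 2\artanh\tau \quad \mbox{and} \quad
vg'(v) = \alpha\tanh 2\alpha = \frac{2\alpha\sqrt\tau}{1+\tau}.$$
Therefore,
$$4\,\dot\Gamma = \frac{\alpha\sqrt\tau}{1+\tau} + \alpha^2 - 2\artanh\tau.$$
Finally,
$$\alpha\sqrt\tau = \sum_{i \geq 1} \frac{\tau^i}{2i-1}
\quad \mbox{and} \quad
\tau\,\frac{d(\alpha^2)}{d\tau} = \frac{\alpha\sqrt\tau}{1-\tau}.$$
Taking $j$ times the coefficient of $\tau^j$ gives the claim.
\end{proof}

For example, this gives $\sigma_2'(2) = \frac{8}{15}$, in agreement with the
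formula for $\sigma_2$ in \S\ref{sec:low}.

\begin{proof}[Proof of Lemma~\ref{simple}]
Write $p = 2h+1$, and note that $m < 2h$. The coefficient of $t^i$ in $Q(t)$
is $2^{2i}\beta_{2i}/(2i)!$, where $\beta_{2i}$ is a Bernoulli number. By the
von Staudt--Clausen theorem, this coefficient lies in $\Z_{(p)}$ if $i < h$,
and in $\frac1p\Z_{(p)}$ if $h \leq i < 2h$. Among power series with constant
term $1$, this property is preserved by products and inverses, because a
monomial of degree less than $2h$ has at most one factor of degree at least
$h$. Hence $p\,\sigma_m$ is a symmetric polynomial in $\lambda_1$ and
$\lambda_2$ with coefficients in $\Z_{(p)}$. So it lies in $\Z_{(p)}[a]$.

Let $j = m+1$. Since $p \leq 2j-1 < 2p$, exactly one of the denominators
$2i-1$ in Lemma~\ref{derivative} is divisible by $p$, and it is equal to $p$.
The corresponding numerator is $1 \pm j$. Since $2 \leq j \leq p-2$, this is
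not divisible by $p$. Therefore, $p\,\sigma_m'(2)$ is a unit in $\Z_{(p)}$.
\end{proof}

\end{document}
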